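\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\W}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\PH}{\mathcal{PH}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Stable Ergodicity of Symplectomorphisms]{A Criterion for Ergodicity and the Pugh--Shub Conjecture for Symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37D30. Secondary: 37A25, 37C20, 37J11.}

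\begin{abstract}
We give a criterion for the ergodicity of accessible partially hyperbolic diffeomorphisms which is checked at one periodic orbit. It needs no center bunching, no dynamical coherence and no information on the Lyapunov exponents of volume. We deduce that stable ergodicity is $C^1$-dense among partially hyperbolic symplectomorphisms, with center of any dimension: each of them is $C^1$-approximated by a smooth one whose $C^2$-small symplectic perturbations all have the Kolmogorov property. On a $C^1$-open and dense set, the approximation holds in every $C^r$ topology.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves a criterion for ergodicity and applies it to the stable ergodicity problem in the symplectic category.

\subsection{Stable ergodicity}
Let $M$ be a closed connected manifold with a smooth volume. A diffeomorphism $f$ is \emph{partially hyperbolic} if there is an invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\ne0$, and a metric such that
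$$\|Dfv^s\|<1<\|Dfv^u\|,\qquad \|Dfv^s\|<\|Dfv^c\|<\|Dfv^u\|$$
for unit vectors $v^*\in E^*_x$. The bundles $E^s,E^u$ are tangent to foliations $\W^s,\W^u$. An \emph{$su$-path} is a concatenation of finitely many \emph{legs}, each contained in a leaf of one of them. One calls $f$ \emph{accessible} if any two points are joined by an $su$-path.

Pugh and Shub \cite{PS} conjectured that, among conservative partially hyperbolic maps, those whose $C^2$-small conservative perturbations are all ergodic are dense. Dolgopyat and Wilkinson \cite{DW} proved that accessibility holds on a $C^1$-open and dense set, both for volume preserving and for symplectic maps. Two ways of passing from accessibility to ergodicity have been central.

The first assumes \emph{center bunching}, a near conformality of $Df|E^c$ (Burns and Wilkinson \cite{BW}, see also \cite{HHU}). This assumption fails on open sets once $\dim E^c\ge2$.

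The second uses nonzero Lyapunov exponents and blenders. It was introduced by F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz, Tahzibi and Ures \cite{HHTU1,HHTU2}, who obtained the $C^1$-density of stable ergodicity for volume preserving maps with two-dimensional center. Avila, Crovisier and Wilkinson \cite{ACW} extended this to all center dimensions. A further mechanism for two-dimensional centers, based on expansion on average, appears in \cite{Co}.

\subsection{Symplectomorphisms}
Let $(M,\omega)$ be symplectic. Write $\Diff^r_\omega(M)$ for the space of $C^r$ symplectomorphisms and $\PH^1_\omega(M)$ for the partially hyperbolic elements of $\Diff^1_\omega(M)$. Their splittings are taken with $\dim E^s=\dim E^u$. The strategy of \cite{HHTU1,ACW} is not available here: by Bochi's theorem \cite{Bo}, a $C^1$-generic non-Anosov element of $\PH^1_\omega(M)$ has zero center exponents for its finest splitting. The closest earlier result is the following.

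\begin{theorem}[Avila--Bochi--Wilkinson \cite{ABW}]
Ergodicity holds on a residual subset of $\PH^1_\omega(M)$.
\end{theorem}

Its proof inserts an Anosov--Katok map in a periodic center disk, and does not produce an open set of ergodic maps. As far as we know, the density of stable ergodicity in $\PH^1_\omega(M)$ has remained open. We prove it in Theorem \ref{C}.

The idea is as follows. Accessibility carries a Lebesgue point of an invariant function to a given periodic point $p$, distorting scales by a fixed power. If the center exponents of $p$ are very small, orbits stay near $p$ long enough for this loss to be harmless. During that time, thin $su$-quadrilaterals act near $p$ almost as translations, and they force the function to have a limiting average at $p$. This limit is then the value of the function at almost every point.

The use of an almost neutral periodic orbit comes from \cite{ABW}. The translations are measured by an obstruction to the regularity of $E^s$ of the kind studied by Hasselblatt \cite{Ha}. We call it a template, after the related objects of Tsujii and Zhang \cite{TZ}.

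We should say what is not proved. Stability refers to $C^2$-small perturbations, as in \cite{PS}, while \cite{HHTU2,ACW} allow $C^1$-small ones. The $C^r$-density is obtained only on a $C^1$-open and dense set. Whether accessibility alone implies ergodicity is not decided here.

\section{A Criterion for Ergodicity}

We use the following standard facts \cite{BP,PS72,PSW}.

\begin{proposition}\label{reg}
Each partially hyperbolic $C^1$ diffeomorphism has a $C^1$-neighborhood and a number $\theta\in(0,1)$ such that, for every $C^2$ map $f$ in the neighborhood:
\begin{enumerate}
\item $E^s$, $E^u$ and the local holonomies of $\W^s,\W^u$ are $\theta$-H\"older;
\item a local holonomy $h$ between $C^2$ disks uniformly transverse to the foliation is absolutely continuous. Its Jacobian at $x$ is a positive continuous function of the tangent planes of the disks at $x$ and $h(x)$, and $|\log\Jac h(x)|\le C\delta^\theta$, where $\delta$ is the distance between these planes in the Grassmann bundle.
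\end{enumerate}
\end{proposition}

We call $\theta$ a \emph{regularity exponent} of $f$. The constant $C$ depends on $f$.

\begin{definition}
Let $0<\eps\le1/100$. A point $p$ of period $\ell$ is \emph{$\eps$-weak} if there are $\Lambda>0$ and $0<\chi<\eps\Lambda$ such that the eigenvalues $\lambda$ of $A=D_pf^\ell$ satisfy:
\begin{enumerate}
\item $\chi<|\log|\lambda||<(1+\eps)\chi$ for every eigenvalue on $E^c$;
\item on each of $E^s$ and $E^u$, the minimum of $|\log|\lambda||$ lies in $(\Lambda,\Lambda+\eps\chi)$.
\end{enumerate}
\end{definition}

This is a $C^1$-open condition. Fix such a point, with its constants, and put
$$F=f^\ell,\qquad \chi'=(1+\eps)\chi,\qquad \kappa=e^{\chi'-\Lambda}.$$
Write $T_pM=E^s\oplus E^-\oplus E^+\oplus E^u$, where $E^-$ and $E^+$ are the contracting and expanding parts of $E^c_p$. Restrictions of $A$ are denoted $A_s,A_-,A_{cu}$, and so on. Let $E^w\subset E^s$ be the nonzero spectral subspace on which $|\log|\lambda||<\Lambda+\eps\chi$. Choose an inner product making the four spaces orthogonal, with
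\begin{equation}\label{norms}
\begin{gathered}
\|A_s\|,\|A_u^{-1}\|<e^{-\Lambda},\qquad \|A_s^{-1}|E^w\|<e^{\Lambda+\eps\chi},\\
\|A_-\|,\|A_+^{-1}\|<e^{-\chi},\qquad \|A_-^{-1}\|,\|A_+\|<e^{\chi'}.
\end{gathered}
\end{equation}

Assume that $f$ is $C^2$. Take a small $C^2$ chart at $p$ with values in $T_pM$, whose derivative at $p$ is the identity. In this chart $E^s_x$ is the graph of a linear map $T(x):E^s\to E^{cu}$, with $T(0)=0$. Let $T_c$ and $T_-$ be its components in $E^c$ and $E^-$.

\begin{lemma}\label{rec}
Suppose that $DF(x)$ sends the graph of $T$ to that of $T_1$, and $DF(x')$ sends the graph of $T'$ to that of $T_1'$, all four maps having norm at most $1$. Then
$$T'-T=S^{-1}(T_1'-T_1)P+O(|x-x'|),$$
where $S=A_{cu}+O(|x|)$ and $P=A_s+O(|x'|)$. In particular $\|S^{-1}\|\|P\|\le\kappa$ if the chart is small. The constants are uniform on a $C^2$-neighborhood of $F$.
\end{lemma}

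\begin{proof}
Let $D_{ij}$ and $D'_{ij}$ be the blocks of $DF(x)$ and $DF(x')$ on $E^s\oplus E^{cu}$. Then $T_1(D_{11}+D_{12}T)=D_{21}+D_{22}T$, and likewise with primes. Subtract the two identities and take $S=D_{22}-T_1D_{12}$ and $P=D'_{11}+D'_{12}T'$.
\end{proof}

Let $t\in\W^u_{loc}(p)$, so that $|F^{-k}t|\le Ce^{-\Lambda k}|t|$. Lemma \ref{rec}, with $x=p$, gives
$$T(F^{-1}t)=A_{cu}^{-1}T(t)A_s+O(|t|).$$
By \eqref{norms}, the sequence below therefore has increments $O(e^{(\eps-1)\chi k}|t|)$, and we can define the \emph{template}
\begin{equation}\label{templ}
\cT(t)=\lim_{k\to\infty}A_-^k\,T_-(F^{-k}t)\,A_s^{-k}|E^w\ \in\operatorname{Hom}(E^w,E^-).
\end{equation}
It satisfies
\begin{equation}\label{templ2}
\cT(t)=T_-(t)|E^w+O(|t|),\qquad \cT(F^{-1}t)=A_-^{-1}\cT(t)A_s.
\end{equation}
A change of chart alters $T(x)$ by $O(|x|)$, so it does not alter $\cT$.

\begin{definition}
An $\eps$-weak point is \emph{nondegenerate} if the vectors $\cT(t)e$, with $t\in\W^u_{loc}(p)$ and $e\in E^w$, span $E^-$, and the corresponding vectors for $f^{-1}$ span $E^+$.
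\end{definition}

\begin{maintheorem}\label{A}
Let $f$ be a $C^2$ volume preserving partially hyperbolic diffeomorphism with regularity exponent $\theta$. Suppose that almost every point is joined to a periodic point $p$ by an $su$-path with at most $N$ legs. If $p$ is $\eps$-weak for $\eps=\theta^{2N+3}/100$ and is nondegenerate, then $f$ has the Kolmogorov property. In particular it is ergodic and mixing.
\end{maintheorem}

Apart from $\theta$, nothing is assumed about the derivative of $f$ along the center away from the orbit of $p$. The nondegeneracy hypothesis is typical:

\begin{maintheorem}\label{B}
Let $2\le r\le\infty$, and let $f$ be a $C^r$ partially hyperbolic symplectomorphism with an $\eps$-weak periodic point $p$. The nearby symplectomorphisms for which the continuation of $p$ is nondegenerate form a $C^2$-open set, and $f$ is in the $C^r$-closure of this set.
\end{maintheorem}

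Call a symplectomorphism \emph{stably Kolmogorov} if it has a neighborhood in $\Diff^2_\omega(M)$ all of whose elements have the Kolmogorov property. Such a map is stably ergodic.

\begin{maintheorem}[Pugh--Shub conjecture for symplectomorphisms]\label{C}
There is a $C^1$-open and dense set $\cO\subset\PH^1_\omega(M)$ such that, for every $2\le r\le\infty$, the stably Kolmogorov maps are $C^r$-dense in $\cO\cap\Diff^r_\omega(M)$. In particular, smooth stably Kolmogorov maps are $C^1$-dense in $\PH^1_\omega(M)$.
\end{maintheorem}

\begin{corollary}\label{dich}
Every symplectomorphism is $C^1$-approximated by smooth ones which either are stably Kolmogorov or have a $C^\infty$-neighborhood of nonergodic symplectomorphisms.
\end{corollary}

\section{Slides and Proof of Theorem \ref{A}}

Every element of the Pinsker $\sigma$-algebra of $f$ agrees mod $0$ with a union of stable leaves, and also with a union of unstable leaves \cite{BP}. Let $\varphi:M\to[0,1]$ be measurable, constant on unstable leaves, and equal almost everywhere to a function constant on stable leaves. It suffices to show that $\varphi$ is almost everywhere constant. Put
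$$\vartheta=\theta^{N+1},\qquad L=4/\vartheta^2,\qquad\text{so that}\quad L\eps=\theta/25 .$$

Consider a chart in which stable leaves are graphs over a coordinate $x_s$. The \emph{slide} $H_v$ sends $x$ to the point of its local stable leaf with coordinate $x_s+v$. By Proposition \ref{reg} and Fubini's theorem, $H_v$ and its inverse are $\theta$-H\"older, the Jacobian of $H_v$ is continuous and equal to $1+O(|v|^\theta)$, and $\varphi\circ H_v=\varphi$ almost everywhere. Unstable slides are defined in the same way.

\subsection{Orbit segments near $p$}
Since $2\chi'<\Lambda$, the point $p$ has $C^2$ local center-stable and center-unstable manifolds \cite{HPS}. Choose the chart $x=(x_s,y,x_u)$, with $y\in E^c$, so that these two manifolds and $\W^s_{loc}(p)$, $\W^u_{loc}(p)$ are coordinate subspaces. We write $z=(x_s,y)$ and $x_j=F^jx$, and we identify $t\in E^u$ with $(0,0,t)$. Integrals are taken against Lebesgue measure in the chart.

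\begin{lemma}\label{orb}
There is $\rho>0$ with the following properties for all large $n$. If $z=(a,y)$ with $|a|\le\rho$ and $|y|\le\rho e^{-\chi'n}$, and if $|b|\le\rho$, there is a unique point $x=\Theta(z,b)=(z,x_u)$ such that $x_0,\dots,x_n$ lie in the chart and $(x_n)_u=b$. For two such points $x,x'$:
\begin{enumerate}
\item $|(x_j)_s|\le e^{-\Lambda j}|a|$, \ $|(x_j)_u|\le e^{-\Lambda(n-j)}|b|$, \ $|y_j|\le Ce^{\chi'j}(|y|+e^{-\Lambda n})$;
\item $|x_j-x_j'|\le C\big(e^{\chi'j}|z-z'|+e^{-\Lambda(n-j)}|b-b'|\big)$;
\item $\Theta(\cdot,b)$ parametrizes a $C^2$ graph over $z$ with slope $O(\kappa^n)$;
\item $\Theta$ is a diffeomorphism, and the logarithms of its Jacobian at $(z,b)$ and $(z',b')$ differ by at most $C\sum_{j\le n}|x_j-x'_j|$;
\item $\|T(x)-T(x')\|\le C|z-z'|+C\kappa^n\min\big\{1,(e^{\chi'n}|z-z'|+|b-b'|)^\theta\big\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two bounds in (1) follow from \eqref{norms} and the invariance of $\{x_s=0\}$ and $\{x_u=0\}$. The center component of $F(x_s,0,x_u)$ vanishes when $x_s=0$ or $x_u=0$. Hence
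$$|y_{j+1}|\le e^{\chi'}|y_j|+C|(x_j)_s||(x_j)_u|,$$
which gives the third bound.

The cone $\{|v_z|\le|v_u|\}$ is forward invariant, both for tangent vectors and for differences of points. Inside it $|v_u|$ grows by at least $e^\Lambda$ at each step, and outside it $|v_z|$ grows by at most $e^{\chi'}$. This gives (2). It also shows that the images of the disk $\{z\}\times E^u$, cut to the chart, are graphs over $x_u$. By (1) they do not leave the chart in the $z$ direction. So $\Theta$ exists and is a diffeomorphism.

For (3), let $v_j$ be the orbit of a tangent vector to the graph. Then $(v_n)_u=0$ and $|v_j|\le Ce^{\chi'j}|v_0|$. Since $\partial_zF_u=O(|x_u|)$,
$$|(v_j)_u|\le e^{-\Lambda}|(v_{j+1})_u|+Ce^{-\Lambda(n-j)}e^{\chi'j}|v_0|,$$
and summation gives (3).

Item (4) is bounded distortion. The Jacobian is a product of $n$ uniformly Lipschitz positive functions of the point $x_j$ and the plane $DF^j(x)E^u$, and the graph transform contracts such planes.

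Finally, Lemma \ref{rec} gives
$$\|T(x)-T(x')\|\le\kappa^n\|T(x_n)-T(x_n')\|+C\sum_{j<n}\kappa^j|x_j-x_j'|.$$
Now (5) follows from (2), from $\kappa e^{\chi'}<1<\kappa e^\Lambda$, and from the H\"older continuity of $T$.
\end{proof}

\subsection{Averages at scale $\eta$}
Given a small $\eta>0$, let $n$ be the least integer with $e^{(\chi/2-\Lambda)n}\le\eta$, and put
$$\sigma=e^{-\chi n/2},\qquad\beta=e^{-\Lambda n/2}.$$
From $\chi<\eps\Lambda$ and $L\eps=\theta/25$ we get, for small $\eta$,
\begin{equation}\label{scales}
\begin{gathered}
e^{-\Lambda n}\le\sigma\eta,\qquad e^{\chi'n}\eta\le\beta\le\sigma,\qquad\kappa^n\beta^\theta\le\eta,\\
\kappa^n\le\eta^{2/L},\qquad e^{\chi'n}\eta^{1/L}\le\sigma^{1/\theta}.
\end{gathered}
\end{equation}
Call $z=(a,y)$ \emph{admissible} if $|a|\le\sigma$ and $|y|\le C\eta^{1/L}$ for a fixed constant $C$. By Lemma \ref{orb}(5),
\begin{equation}\label{lip}
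\|T(x)-T(x')\|=O(\eta)\quad\text{if }|z-z'|=O(\eta)\text{ and }|b-b'|=O(\beta).
\end{equation}

A \emph{test function} is a smooth function supported in the unit ball; constants may depend on it. For a test function $\psi$ of the variable $z$, set
$$I(z,\psi)=\int\varphi(z+\eta\zeta,0)\,\psi(\zeta)\,d\zeta .$$
Let $z$ be admissible. The unstable holonomy from the graph $\Theta(\cdot,b)$ to $\{x_u=0\}$ preserves $\varphi$ and changes the $z$ coordinate by $O(e^{-\Lambda n})=O(\sigma\eta)$. By Lemma \ref{orb}(3) its Jacobian is $1+O(\sigma^\theta)$. Hence, for every $|b|\le\rho$,
\begin{equation}\label{slab}
\int\varphi\big(\Theta(z+\eta\zeta,b)\big)\psi(\zeta)\,d\zeta=I(z,\psi)+O(\sigma^\theta).
\end{equation}

\begin{lemma}\label{slide}
Let $z=(a,y)$ be admissible, $|a+v|\le\sigma$ and $|b|\le\rho/2$. Let $z^*=(a+v,y^*)$ be the $z$ coordinate of $H_v\Theta(z,b)$. Then $|y^*|\le C(|y|+\kappa^n)$ and
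$$I(z^*,\psi)=I(z,\psi)+O(\sigma^\theta).$$
\end{lemma}

\begin{proof}
Let $x=\Theta(z,b)$ and $x(q)=H_{qv}x$ for $0\le q\le1$. Then $\dot x=(v,T(x)v)$. The $j$th iterates of $x(q)$ and $x$ are $O(|v|e^{-\Lambda j})$ apart, so the $b$ coordinate changes by $O(e^{-\Lambda n})$ along the leg. Since $T$ vanishes on $\W^s_{loc}(p)$, Lemma \ref{orb}(5) gives $|\dot y|\le C|v|(|y|+\kappa^n)$. This proves the bound on $y^*$, and shows that the leg stays in the image of $\Theta$.

Now take $(z',b')$ with $|z'-z|\le2\eta$ and $|b'-b|\le2\beta$, and slide it as well. By \eqref{lip} and a continuity argument, the difference of the $z$ coordinates of the two legs changes by $O(|v|\eta)$.

Consider $G=\Theta^{-1}H_v\Theta$ in the coordinates $\big(\frac{z'-z}\eta,\frac{b'-b}\beta\big)$ in the source and $\big(\frac{z'-z^*}\eta,\frac{b'-b}\beta\big)$ in the target. We have shown that $G$ is $O(\sigma)$-close to the identity on the product of the balls of radius $2$. The same holds for $G^{-1}$. By Lemma \ref{orb}(4), the Jacobian of $G$ is $1+O(\sigma^\theta)$, and $G$ preserves $\varphi\circ\Theta$ almost everywhere.

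Integrate $\varphi\circ\Theta$ against $\psi\otimes\gamma$, where $\gamma$ is a test function of the second variable with integral $1$, and change variables by $G$. The result follows from \eqref{slab}.
\end{proof}

The value of $b$ is at our disposal in Lemma \ref{slide}. The next lemma shows how the slide depends on it.

\begin{lemma}\label{asy}
There is $C_0$ with the following property. Fix $t\in E^u$ with $|t|\le\rho/2$, and $e\in E^w$. Let $x=\Theta(z,b)$ and $x'=\Theta(z',b')$, where $z$ is admissible, $|z-z'|\le\eta$, $|b|\le\beta$ and $|b'-t|\le\beta$. Then
$$\big(T_c(x')-T_c(x)\big)A_s^{-n}e=A_-^{-n}\big(T_-(t)e+R\big)+O(e^{2\chi n/3}),$$
where $R\in E^-$ and $|R|\le C_0|t||e|$.
\end{lemma}

\begin{proof}
We have $|A_s^{-n}e|\le e^{(\Lambda+\eps\chi)n}|e|$. So an error $O(\eta)$ in $T$ contributes $O(e^{(1/2+\eps)\chi n})$, which is acceptable. By \eqref{lip} we may therefore assume $z'=z$, $b=0$ and $b'=t$.

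By Lemma \ref{orb} and \eqref{scales},
$$|x_j|=O(\sigma),\qquad|x_j-x_j'|\le C|t|e^{-\Lambda(n-j)},\qquad|x_n|+|x_n'-t|=O(\sigma^{1/\theta}).$$
Put $\Delta_j=T(x_j')-T(x_j)$. Then $\Delta_n=T(t)+O(\sigma)$. Lemma \ref{rec} gives first $\|\Delta_j\|\le C\kappa^{n-j}$, and then
$$\Delta_j=A_{cu}^{-1}\Delta_{j+1}A_s+R_j+O(\sigma\kappa^{n-j}),\qquad\|R_j\|\le C|t|e^{-\Lambda(n-j)}.$$
Therefore
$$\Delta_0A_s^{-n}e=A_{cu}^{-n}T(t)e+\sum_{j<n}A_{cu}^{-j}R_jA_s^{j-n}e+O\big(n\sigma e^{(1+2\eps)\chi n}\big).$$
The last term is $O(e^{2\chi n/3})$. Moreover $|R_jA_s^{j-n}e|\le C|t||e|e^{\eps\chi(n-j)}$. So the $E^+$ component of the first two terms is $O(e^{\eps\chi n})$. Their $E^-$ component is $A_-^{-n}(T_-(t)e+R)$, where
$$|R|\le\sum_{j<n}\|A_-^{n-j}\|\,|R_jA_s^{j-n}e|\le C|t||e|\sum_{k\ge1}e^{(\eps-1)\chi k}.\qedhere$$
\end{proof}

\begin{proposition}\label{der}
There is $c>0$ such that $I\big((0,y),\partial_{e_0}\psi\big)=O(\eta^c)$ for every unit vector $e_0\in E^-$, uniformly for $|y|\le\eta^{1/L}$.
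\end{proposition}

\begin{proof}
By nondegeneracy there are pairs $(\bar t_i,\bar e_i)$ such that the vectors $\cT(\bar t_i)\bar e_i$ form a basis of $E^-$. Put $t_i=F^{-k}\bar t_i$ and $e_i=A_s^{-k}\bar e_i$. Then $|t_i||e_i|=O(e^{\eps\chi k})$. By \eqref{templ2}, if $|R_i|\le C_0|t_i||e_i|$, then
$$f_i:=T_-(t_i)e_i+R_i=A_-^{-k}\big(\cT(\bar t_i)\bar e_i+O(e^{(\eps-1)\chi k})\big).$$
Fix $k$ large. Then, whatever the $R_i$ are, the $f_i$ form a basis of $E^-$ whose dual basis is uniformly bounded.

Let $\mu=\theta\chi/4$, so that $\sigma^\theta=e^{-2\mu n}$, and let
$$v_i=\eta e^{-(\mu+\chi)n}A_s^{-n}e_i .$$
Then $|v_i|\le\sigma$ for small $\eta$. Slide $(0,y,0)$ by $-v_i$ to a point $\Theta(z,b)$; here $b=O(e^{-\Lambda n})$. Next slide $\Theta(z,t_i)$ by $v_i$. We arrive at a point whose $z$ coordinate has the form $(0,y+w_i)$. Two applications of Lemma \ref{slide} give
\begin{equation}\label{per}
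I\big((0,y+w_i),\psi\big)=I\big((0,y),\psi\big)+O(e^{-2\mu n}).
\end{equation}

Compare the two legs issuing from $\Theta(z,b)$ and $\Theta(z,t_i)$ in the direction $v_i$. By Lemma \ref{orb}(5) and Gronwall's inequality, their $z$ coordinates stay within distance
$$C|v_i|\kappa^n\le C\eta e^{(2\eps\chi-\mu)n}\le\eta .$$
In particular this bounds $|w_i|$. Integrating Lemma \ref{asy} along the legs, we get
\begin{equation}\label{w}
w_i/\eta=e^{-\mu n}\big(e^{-\chi n}A_-^{-n}f_i+O(e^{-\chi n/3})\big),
\end{equation}
with vectors $f_i$ as above. The left side of \eqref{per} equals $I\big((0,y),\psi(\cdot-w_i/\eta)\big)$. So Taylor's formula gives
\begin{equation}\label{tay}
I\big((0,y),\partial_{w_i/\eta}\psi\big)=O(e^{(4\eps\chi-2\mu)n}).
\end{equation}

The vector $e^{\chi n}A_-^ne_0$ has norm at most $1$, so it equals $\sum c_if_i$ with bounded $c_i$. By \eqref{w},
$$e_0=e^{\mu n}\sum c_iw_i/\eta+O(e^{-\chi n/3}).$$
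Since $4\eps\chi\le\mu/2$, \eqref{tay} yields $I\big((0,y),\partial_{e_0}\psi\big)=O(e^{-\mu n/2})$, which is a positive power of $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
\emph{Step 1: $\varphi$ has a limiting average near $p$.} For a test function $\phi$ of all the variables and $|y|\le\eta^{1/L}$, put
$$\mathcal A(y,\eta,\phi)=\int\varphi\big((0,y,0)+\eta\zeta\big)\phi(\zeta)\,d\zeta,\qquad\bar\phi=\int\phi\,d\zeta_u .$$
On the ball concerned, unstable leaves have slope $O(\eta^{\theta/L})$. Projecting each plane $\{x_u=\text{const}\}$ to $\{x_u=0\}$ along $\W^u$ gives
\begin{equation}\label{amb}
\mathcal A(y,\eta,\phi)=I\big((0,y),\bar\phi\big)+O(\eta^{\theta/L}).
\end{equation}
Decreasing $c$ if necessary, we conclude that $\mathcal A(y,\eta,\partial_e\phi)=O(\eta^c)$ for $e\in E^u$, because $\overline{\partial_e\phi}=0$, and for $e\in E^-$, by Proposition \ref{der}. The hypotheses are symmetric under $f\mapsto f^{-1}$, and $\mathcal A$ depends only on $\varphi$ mod $0$. So the same estimate holds for $e\in E^s$ and $e\in E^+$, and hence in every direction.

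Fix $\phi\ge0$ with integral $1$. The derivatives of $\mathcal A(y,\eta,\phi)$ in $y$ and in $\eta$ are
$$-\eta^{-1}\mathcal A(y,\eta,\partial\phi)\qquad\text{and}\qquad-\eta^{-1}\mathcal A\big(y,\eta,\operatorname{div}(\zeta\phi)\big).$$
Both are $O(\eta^{c-1})$ in the region $|y|\le\eta^{1/L}$. In particular $\mathcal A(0,\eta,\phi)$ has a limit $\alpha$ as $\eta\to0$. Given $(y,\eta)$ in the region, let $\eta'=\max\{\eta,|y|\}$ and integrate along the broken line
$$(y,\eta)\to(y,\eta')\to(0,\eta')\to(0,0).$$
This gives $\mathcal A(y,\eta,\phi)=\alpha+O(\eta^{c/L})$.

Let $\psi=\bar\phi$. By \eqref{amb}, and by Lemma \ref{slide} with $b=0$ and $v=-a$, we obtain for every fixed $C$
\begin{equation}\label{lim}
\sup\big\{|I(z,\psi)-\alpha|:\ |z|\le C\eta^{2/L}\big\}\longrightarrow0\qquad(\eta\to0).
\end{equation}

\emph{Step 2: the limit is the value of $\varphi$ almost everywhere.} Let $x$ be a Lebesgue point of $\varphi$ which is joined to $p$ by at most $N$ legs. A suitable iterate of $f$ makes any given leg short. Conjugating a slide by that iterate, we get a map from a neighborhood of the first endpoint of the leg to a neighborhood of the second, with the H\"older exponent $\theta$ and a continuous positive Jacobian.

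Compose these maps, and follow them by the map which sends a point near $p$ to the pair formed by its projection to $\{x_u=0\}$ along $\W^u$ and its coordinate $x_u$. We obtain a homeomorphism $\mathcal G$ from a neighborhood of $x$ to a neighborhood of $0$, with $\mathcal G(x)=0$. Both $\mathcal G$ and $\mathcal G^{-1}$ are $\vartheta$-H\"older, the Jacobian of $\mathcal G$ is continuous and positive, and
$$\varphi\circ\mathcal G^{-1}(z,x_u)=\varphi(z,0)\quad\text{almost everywhere.}$$

Let $\phi_\delta$ be the rescaling of $\phi$ to the ball of radius $\delta$ about $x$, in a chart. Let $\Phi_\delta$ be $\phi_\delta\circ\mathcal G^{-1}$, normalized to have integral $1$. Since $x$ is a Lebesgue point and the Jacobian is continuous,
$$\int\varphi(z,0)\,\Phi_\delta(z,x_u)\,dz\,dx_u\longrightarrow\varphi(x)\qquad(\delta\to0).$$
The support of $\Phi_\delta$ has measure $O(\delta^{\dim M})$, so
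$$\|\Phi_\delta(\cdot-h)-\Phi_\delta\|_{L^1}\le C|h|^\vartheta/\delta .$$
Take $\eta=\delta^{2/\vartheta}$. Then replacing $\varphi(z,0)$ by $I(z,\psi)$ changes the last integral by $O(\delta)$. On the support of $\Phi_\delta$ we have $|z|\le C\delta^\vartheta=C\eta^{2/L}$. By \eqref{lim}, the integral tends to $\alpha$. Hence $\varphi(x)=\alpha$ for almost every $x$. \qed

\section{Templates and Proof of Theorem \ref{B}}

We need one point of $\W^u(p)$ that does not come back. The next lemma is a simple case of the keepaway lemma of \cite{HHU}.

\begin{lemma}\label{keep}
There are points $t\in\W^u(p)\setminus\{p\}$, arbitrarily close to $p$ along the leaf, which are not accumulated by their own $f$-orbit.
\end{lemma}

\begin{proof}
Choose $k$ with $\|Df^{-k}|E^u\|\le1/100$, and a point $t_0\ne p$ of $\W^u_{loc}(p)$. It is not periodic. Let $B$ be the ball of radius $\delta$ about $t_0$, with $\delta$ small.

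Let $D$ be an unstable disk of radius $50\delta$. The disks $f^i(D)$, $0\le i<k$, have diameter $O(\delta)$. If $\delta$ is small, at most one of them meets $B$, and it does so in a set of leafwise diameter at most $3\delta$. So $D$ contains an unstable disk $D'$ of radius $\delta$ with $f^i(D')\cap B=\emptyset$ for $0\le i<k$. In turn, $f^k(D')$ contains an unstable disk of radius $50\delta$.

Start with the unstable disk of radius $\delta/2$ about $t_0$. Its iterates of orders $1,\dots,k-1$ avoid $B$, and its $k$th iterate contains a disk of radius $50\delta$. Repeating the construction gives a point $t\in B\cap\W^u(p)$ with $f^i(t)\notin B$ for all $i\ge1$. Its backward orbit converges to the orbit of $p$. The points $F^{-j}t$ have the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
\emph{Openness.} For $g$ near $f$, adjust a fixed smooth chart by an affine map depending continuously on $g$, so that the continuation of $p$ and its invariant subspaces are those of $f$. Each term of the sequence \eqref{templ} depends continuously on $g$ and $t$, because $E^s$ and $\W^u_{loc}(p)$ do. The convergence is uniform on a $C^2$-neighborhood of $f$. So the template, restricted to the continuation of $E^w$, is continuous in $(g,t)$. The same holds for $g^{-1}$. Therefore nondegeneracy is $C^2$-open.

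\emph{Density.} Composing $f$ with a $C^r$-small Hamiltonian map that fixes $p$, we may assume that $A$ has simple spectrum. By \eqref{templ2}, the span of the vectors $\cT(t)e$ is $A_-$-invariant. If it is not $E^-$, it is annihilated by one of the finitely many complex eigencovectors $\xi$ of $A_-$, taken up to scale. For each $\xi$ the condition $\xi\circ\cT\not\equiv0$ is open. So it suffices to obtain this condition, for one given $\xi$, by a $C^r$-small perturbation which does not change $A$. The case of $f^{-1}$ is symmetric.

Suppose that $\xi\circ\cT\equiv0$. Fix $e\in E^w\setminus\{0\}$ and $e'\in E^-$ with $\xi(e')\ne0$. Take $t$ from Lemma \ref{keep}, close to $p$. The symplectic Lie algebra acts transitively on nonzero vectors, so there is $B\in\mathfrak{sp}(T_tM,\omega_t)$ with $Be=e'$ in the chart, and with norm bounded independently of $t$. Let $h_\delta$ be a smooth Hamiltonian flow which fixes $t$, has $D_th_\delta=e^{\delta B}$, and is supported away from the closure of the rest of the orbit of $t$. Put $g=f\circ h_\delta$.

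The orbit of $t$ is the same for $g$ and $f$, and the derivative along it changes only at $t$. So the stable space of $g$ at $t$ is $e^{-\delta B}E^s_t$. Let $\Delta_k$ be the difference between the maps $T$ of $g$ and of $f$ at $F^{-k}t$. Then $\|\Delta_0\|=O(\delta)$ and
$$\Delta_0e=-\delta e'+O(\delta|t|^\theta+\delta^2).$$
Lemma \ref{rec}, with $x=x'$, gives $\|\Delta_k\|\le\|\Delta_0\|$ and
$$\Delta_{k+1}=A_{cu}^{-1}\Delta_kA_s+O\big(e^{-\Lambda k}|t|\delta\big).$$
Summing as in \eqref{templ}, we find
$$\cT_g(t)e-\cT_f(t)e=-\delta e'+O(\delta|t|^\theta+\delta^2).$$
Thus $\xi(\cT_g(t)e)\ne0$ if we first take $t$ close to $p$ and then take $\delta$ small. \qed

\section{Pugh--Shub Conjecture for Symplectomorphisms}

We use two perturbation theorems. The second builds on \cite{HT,SX}.

\begin{theorem}[{\cite{DW}}]\label{acc}
Let $\cV\subset\PH^1_\omega(M)$ be an open set on which a partially hyperbolic splitting has been continued. Then the accessible maps contain an open and dense subset of $\cV$.
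\end{theorem}

\begin{theorem}[{\cite[Section 3]{ABW}}]\label{disk}
Let $f\in\PH^1_\omega(M)$ have $E^c\ne0$. Suppose that no $C^1$-nearby symplectomorphism has a partially hyperbolic splitting with center of smaller dimension. Then $f$ is $C^1$-approximated by symplectomorphisms $g$ having a disk $D$ of dimension $\dim E^c$, tangent to $E^c$, on which some iterate of $g$ is the identity.
\end{theorem}

\subsection{Proof of Theorem \ref{C}}
Let $\cV\subset\PH^1_\omega(M)$ be open and nonempty. We will find a nonempty open subset of $\cV$ in which stably Kolmogorov maps are $C^r$-dense for every $r\ge2$. The union of these subsets is the required set $\cO$.

Choose a map in $\cV$ and a splitting for it whose center has the least dimension occurring in $\cV$. Shrink $\cV$ so that this splitting continues over it. If the center is trivial, all maps in $\cV$ are Anosov, and the $C^2$ ones have the Kolmogorov property \cite{An}. Assume it is not trivial. Shrinking $\cV$ again, we may suppose that its $C^2$ elements share a regularity exponent $\theta$ and, by Theorem \ref{acc}, that all its elements are accessible.

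\emph{A uniform number of legs.} Let $\cV_N$ be the set of maps in $\cV$ for which any two points are joined by at most $N$ legs of length at most $1$. It is closed in $\cV$, since the strong foliations depend continuously on the map.

These sets cover $\cV$. Indeed, fix an accessible map and a point. The sets reached from that point by $j$ such legs are compact and cover $M$, so one of them contains an open set $U$. The sets of points that reach $U$ by $j$ legs of length less than $1$ are open and cover $M$, so one of them is $M$.

By Baire's theorem some $\cV_N$ has nonempty interior, and we replace $\cV$ by this interior. Now fix $\eps=\theta^{2N+3}/100$.

\emph{A weak periodic point.} By Theorem \ref{disk}, there is $g\in\cV$ with a center disk $D$ of periodic points of bounded period. Let $p$ be an interior point of $D$ whose period $\ell$ is maximal among interior points. Nearby points of $D$ have the same period, so $D_pg^\ell$ is the identity on $E^c_p$.

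The space $E^c_p$ is symplectic, and is the $\omega$-orthogonal complement of $E^s_p\oplus E^u_p$. Compose $g$ with a small Hamiltonian map, supported near $p$ and fixing it, whose derivative at $p$ is the identity on $E^s_p\oplus E^u_p$ and is $\operatorname{diag}(e^{-\chi_1}I,e^{\chi_1}I)$ in a symplectic basis of $E^c_p$. The minimum of $|\log|\lambda||$ has the same value $\Lambda_1>0$ on $E^s_p$ and on $E^u_p$, because the map is symplectic.

If $\chi_1>0$ is small, the new map lies in $\cV$. Its point $p$ is $\eps$-weak, with $\chi$ slightly below $\chi_1$ and $\Lambda$ slightly below $\Lambda_1$. This persists on an open set $\cV'\subset\cV$.

\emph{Conclusion.} Let $f\in\cV'$ be of class $C^r$. By Theorem \ref{B}, arbitrarily $C^r$-near $f$ there is a map with a $C^2$-neighborhood, contained in $\cV'$, on which the continuation of $p$ is nondegenerate. Theorem \ref{A} applies to every element of this neighborhood, with the same $\theta$, $N$ and $\eps$. So that map is stably Kolmogorov.

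The last assertion of the theorem follows because smooth symplectomorphisms are dense in $\Diff^1_\omega(M)$ \cite{Ze}. \qed

\subsection{Proof of Corollary \ref{dich}}
In the closure of $\PH^1_\omega(M)$, apply Theorem \ref{C}. Outside it, maps with an elliptic periodic point having simple nonreal eigenvalues are $C^1$-dense \cite{SX}. We may take such a map to be smooth, and perturb it so that the point is nonresonant to order four with a nondegenerate twist. By the KAM theorem \cite{Po}, every $C^\infty$-nearby symplectomorphism has a family of periodic tori of positive volume, and so is not ergodic. \qed

\begin{thebibliography}{99}

\bibitem{An} D.~V.~Anosov, \emph{Geodesic flows on closed Riemannian manifolds of negative curvature}, Proc. Steklov Inst. Math. 90 (1967).

\bibitem{ABW} A.~Avila, J.~Bochi, A.~Wilkinson, \emph{Nonuniform center bunching and the genericity of ergodicity among $C^1$ partially hyperbolic symplectomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 931--979.

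\bibitem{ACW} A.~Avila, S.~Crovisier, A.~Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021), 107496.

\bibitem{Bo} J.~Bochi, \emph{$C^1$-generic symplectic diffeomorphisms: partial hyperbolicity and zero centre Lyapunov exponents}, J. Inst. Math. Jussieu 9 (2010), 49--93.

\bibitem{BP} M.~Brin, Ya.~Pesin, \emph{Partially hyperbolic dynamical systems}, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974), 170--212.

\bibitem{BW} K.~Burns, A.~Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. 171 (2010), 451--489.

\bibitem{Co} B.~Cooper, \emph{Stable ergodicity of expanding on average partially hyperbolic diffeomorphisms with two-dimensional center}, arXiv:2610.24946.

\bibitem{DW} D.~Dolgopyat, A.~Wilkinson, \emph{Stable accessibility is $C^1$ dense}, Ast\'erisque 287 (2003), 33--60.

\bibitem{Ha} B.~Hasselblatt, \emph{Regularity of the Anosov splitting and of horospheric foliations}, Ergodic Theory Dynam. Systems 14 (1994), 645--666.

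\bibitem{HPS} M.~Hirsch, C.~Pugh, M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HT} V.~Horita, A.~Tahzibi, \emph{Partial hyperbolicity for symplectic diffeomorphisms}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006), 641--661.

\bibitem{Po} J.~P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982), 653--696.

\bibitem{PS72} C.~Pugh, M.~Shub, \emph{Ergodicity of Anosov actions}, Invent. Math. 15 (1972), 1--23.

\bibitem{PS} C.~Pugh, M.~Shub, \emph{Stable ergodicity and julienne quasi-conformality}, J. Eur. Math. Soc. 2 (2000), 1--52.

\bibitem{PSW} C.~Pugh, M.~Shub, A.~Wilkinson, \emph{H\"older foliations}, Duke Math. J. 86 (1997), 517--546.

\bibitem{HHTU1} F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz, A.~Tahzibi, R.~Ures, \emph{A criterion for ergodicity of non-uniformly hyperbolic diffeomorphisms}, Electron. Res. Announc. Math. Sci. 14 (2007), 74--81.

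\bibitem{HHTU2} F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz, A.~Tahzibi, R.~Ures, \emph{New criteria for ergodicity and nonuniform hyperbolicity}, Duke Math. J. 160 (2011), 599--629.

\bibitem{HHU} F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz, R.~Ures, \emph{Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle}, Invent. Math. 172 (2008), 353--381.

\bibitem{SX} R.~Saghin, Z.~Xia, \emph{Partial hyperbolicity or dense elliptic periodic points for $C^1$-generic symplectic diffeomorphisms}, Trans. Amer. Math. Soc. 358 (2006), 5119--5138.

\bibitem{TZ} M.~Tsujii, Z.~Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023), 65--158.

\bibitem{Ze} E.~Zehnder, \emph{Note on smoothing symplectic and volume-preserving diffeomorphisms}, Lecture Notes in Math. 597, Springer, 1977, 828--854.

\end{thebibliography}

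\end{document}
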